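\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Gradient bounds in the plane]{Boundedness of the gradient of minimizers in the plane, with no growth condition from above}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{49N60, 35J60, 46E30}
\keywords{Nonuniformly elliptic functionals; $(p,q)$-growth; Lipschitz regularity; Lorentz spaces; Orlicz spaces}

\begin{abstract}
Local minimizers of scalar integral functionals in the plane are shown to be locally Lipschitz continuous for every strictly convex superlinear integrand depending on the gradient. No bound on its growth or on its ellipticity ratio is imposed. The conclusion persists in the presence of a datum in the borderline Lorentz space $L^{2,1}$, under just a power type lower bound for the Hessian of the integrand near infinity. A necessary and sufficient condition for data in Orlicz spaces follows. These results remove every restriction on $q/p$ from the planar theory of $(p,q)$-growth, and settle the two-dimensional case of the nonuniformly elliptic Stein theorem.
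\end{abstract}

\maketitle

\section{Introduction}

The regularity theory of local minimizers of functionals of the form
\begin{equation}\label{J}
\int_\Omega \big(F(\nabla u)-fu\big)\,dx
\end{equation}
hinges on the local boundedness of $\nabla u$. Here, $\Omega$ is an open set in $\R^n$, the function $u$ is real-valued, and $F$ is convex. The known gradient bounds call for a balance in the growth of $F$, and for enough integrability of $f$.

The former requirement is customarily phrased through the $(p,q)$-growth condition
\begin{equation}\label{pq}
\nu|\xi|^{p-2}I\le \nabla^2F(\xi)\le \nu^{-1}|\xi|^{q-2}I\qquad\text{for large $|\xi|$,}
\end{equation}
where $1<p\le q$. When $f=0$, Lipschitz continuity was proved by Marcellini \cite{Ma} for $\frac qp<1+\frac2n$, and by Bella and Sch\"affner \cite{BS1} for $\frac qp<1+\min\{1,\frac2{n-1}\}$. In high dimension, some restriction is unavoidable \cite{Gi, Ma}. If $n=2$, both conditions read $q<2p$, and Sch\"affner \cite{Sc} relaxed them to
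\begin{equation}\label{3p}
q<3p.
\end{equation}
To the best of our knowledge, this is the largest range available for general integrands, and it has been unknown whether any restriction is needed in the plane.

As for $f$, the optimal assumption for the Laplace operator is membership in the Lorentz space $L^{n,1}$ \cite{St, Ci}. It is also sufficient for uniformly elliptic operators of $p$-Laplace type \cite{KM, Ba}. Beck and Mingione \cite{BM} showed that it suffices under \eqref{pq}, provided that $n\ge3$ and $q/p$ is close enough to $1$; see also \cite{BS2}. For $n=2$, their theorem needs $q<2p$ and the stronger assumption
\begin{equation}\label{log2}
f\in L^2(\log L)^\alpha\qquad\text{for some $\alpha>2$,}
\end{equation}
which recurs in \cite{DM}. Since $L^2(\log L)^\alpha$ is locally contained in $L^{2,1}$ as soon as $\alpha>1$, a gap is left even in the scale of Orlicz spaces.

Both questions are answered here. If $n=2$ and $f=0$, strict convexity and superlinearity of $F$ are enough for local Lipschitz continuity. If $n=2$ and $f\in L^{2,1}$, the first inequality in \eqref{pq} is enough, and the second one can be dropped. Moreover, data from the Orlicz space $L^A$ always yield bounded gradients if and only if
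\begin{equation}\label{super}
\int^\infty\frac{t}{A(t)}\,dt<\infty.
\end{equation}

The proof has two parts. The first one is topological. We show that, for large $|\xi|$, the function $u(x)-\xi\cdot x$ has no more saddle points in a disc than it has extrema in a larger disc. Integration in $\xi$ produces a second-order estimate on the set where $|\nabla u|$ is large, which contains neither a cut-off term nor an ellipticity ratio. Arguments on saddle points and level lines are classical in the plane, and go back to Bernstein and Rad\'o; see also \cite{Fi, Al}. The counting inequality seems to be new.

The second-order estimate settles the case when $f=0$, but is subcritical otherwise, since $W^{1,2}$ is not embedded into $L^\infty$. The way past this point has a parallel in the work of Alberico, Cianchi, Pick and Slav\'ikov\'a \cite{ACPS} on fractional Orlicz-Sobolev spaces. Their criterion for boundedness, in the case of one derivative in two dimensions, takes the form \eqref{super}. They reach it without Campanato type estimates, by exploiting a whole family of subcritical inequalities. No single member of the family implies boundedness, but one that is adapted to the distribution function of the function under study does. We also use a family of subcritical estimates, indexed by the step $h$ of a difference quotient, instead of a Young function. Each member controls the gradient outside a set of measure of order $h^2$, and the choice of $h$ according to the measure of a level set of the gradient forces that set to be negligible. Campanato type decay estimates are not an option here, as their constants depend on the ellipticity ratio.

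\section{Background}

From now on, $n=2$. We denote by $B_r(x)$ the open disc with center $x$ and radius $r$, and set $B_r=B_r(0)$. Also,
$$\Delta^hv(x)=v(x+he_1)-v(x),$$
where $e_1,e_2$ are the coordinate unit vectors. Matrices are endowed with the Euclidean norm.

\subsection{Function spaces}

The \emph{Lorentz space} $L^{2,1}(E)$ on a measurable set $E\subset\R^2$ is defined by the finiteness of
$$\|f\|_{L^{2,1}(E)}=\int_0^\infty|\{x\in E:|f(x)|>t\}|^{\frac12}\,dt.$$
This functional is a norm, and it dominates $\|f\|_{L^2(E)}$. On $\R^2$, it is not increased by mollification. Both norms are preserved by the scaling $f\mapsto rf(r\,\cdot)$.

A \emph{Young function} is a convex, left-continuous, non-constant function $A:[0,\infty)\to[0,\infty]$ with $A(0)=0$. One has that $f\in L^A_{\rm loc}(\Omega)$ if, on each compact subset of $\Omega$, the function $A(|f|/\lambda)$ is integrable for some $\lambda>0$.

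We shall often use the Sobolev inequality
\begin{equation}\label{sob}
\|\varphi\|_{L^2}\le\|\nabla\varphi\|_{L^1}\qquad\text{for $\varphi\in W^{1,1}(\R^2)$.}
\end{equation}

\subsection{Minimizers and regular problems}

Let $F:\R^2\to[0,\infty)$ be convex, and let $f\in L^2_{\rm loc}(\Omega)$. A function $u\in W^{1,1}_{\rm loc}(\Omega)$ is a \emph{local minimizer} of \eqref{J} if $F(\nabla u)\in L^1_{\rm loc}(\Omega)$ and
$$\int_B\big(F(\nabla u)-fu\big)\,dx\le\int_B\big(F(\nabla v)-fv\big)\,dx$$
for every disc $B\Subset\Omega$ and every $v\in u+W^{1,1}_0(B)$.

The function $F$ is \emph{superlinear} if $F(\xi)/|\xi|\to\infty$ as $|\xi|\to\infty$. It is \emph{strictly convex near infinity} if there exists $t_0>0$ such that $F$ is not affine on any nondegenerate segment contained in $\{|\xi|>t_0\}$.

The following fact is classical; see \cite[Chapter 4]{LU} or \cite[Chapters 8 and 10]{Giu}. Assume that $F$ is smooth and that, for some $m\ge2$, the eigenvalues of $\nabla^2F(\xi)$ lie between two positive multiples of $(1+|\xi|^2)^{\frac{m-2}2}$. If $f,\overline u\in C^\infty(\overline B)$, then \eqref{J}, with $\Omega=B$, has a minimizer in $\overline u+W^{1,m}_0(B)$, which is smooth in $B$ and solves the Euler equation.

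The a priori estimates are stated in the following setting. Let $K:(0,\infty)\to(0,\infty)$ and $\Lambda>0$. We call $(F,f,u)$ a \emph{regular problem with bounds $(K,\Lambda)$} if $F\in C^\infty(\R^2)$ has a positive definite Hessian, the field $\sigma=\nabla F$ satisfies
\begin{equation}\label{S}
L\big(|\xi|+|\sigma(\xi)|\big)\le\sigma(\xi)\cdot\xi+K(L)\qquad\text{for $\xi\in\R^2$ and $L>0$,}
\end{equation}
and the functions $u,f\in C^\infty(B_{20})$ fulfill
\begin{equation}\label{EL}
-\dv\sigma(\nabla u)=f\quad\text{in $B_{20}$,}\qquad\qquad\|\nabla u\|_{L^1(B_{20})}+\|f\|_{L^2(B_{20})}\le\Lambda.
\end{equation}
In particular, $\sigma$ is \emph{monotone}, namely $(\sigma(\xi)-\sigma(\eta))\cdot(\xi-\eta)\ge0$ for all $\xi,\eta\in\R^2$.

\section{Main results}

We begin with functionals without a datum. Neither smoothness nor any quantitative form of ellipticity is needed.

\begin{theorem}{\rm{\bf[Lipschitz continuity without growth conditions]}}\label{T1}
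Let $F:\R^2\to[0,\infty)$ be convex, superlinear, and strictly convex near infinity. Then, every local minimizer $u$ of \eqref{J}, with $f=0$, is locally Lipschitz continuous in $\Omega$. If $B_R(x_0)\Subset\Omega$, then $\|\nabla u\|_{L^\infty(B_{R/40}(x_0))}$ admits a bound depending only on $F$ and on an upper bound for the mean value of $F(\nabla u)$ over $B_R(x_0)$.
\end{theorem}

A borderline datum is allowed under the one-sided condition
\begin{equation}\label{E}
\nabla^2F(\xi)\ge\nu|\xi|^{p-2}I\qquad\text{in the sense of distributions in $\{|\xi|>t_0\}$,}
\end{equation}
for some $p>1$, $\nu>0$ and $t_0>0$. Arbitrary degeneracy is admitted in $\{|\xi|\le t_0\}$.

\begin{theorem}{\rm{\bf[Data in $L^{2,1}$]}}\label{T2}
Let $F:\R^2\to[0,\infty)$ be a convex function satisfying \eqref{E}, and let $f\in L^{2,1}_{\rm loc}(\Omega)$. Then, every local minimizer $u$ of \eqref{J} is locally Lipschitz continuous in $\Omega$. If $B_R(x_0)\Subset\Omega$, then $\|\nabla u\|_{L^\infty(B_{R/40}(x_0))}$ admits a bound depending only on $F$ and on upper bounds for the mean value of $F(\nabla u)$ over $B_R(x_0)$ and for $\|f\|_{L^{2,1}(B_R(x_0))}$.
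\end{theorem}

The last result shows that the whole class of integrands obeying \eqref{E} admits the same Orlicz data as the Dirichlet integral.

\begin{theorem}{\rm{\bf[Admissible Orlicz data]}}\label{T3}
Let $A$ be a Young function, and let $\Omega\ne\emptyset$. The following statements are equivalent:

\smallskip\noindent
{\rm(i)} Condition \eqref{super} holds.

\smallskip\noindent
{\rm(ii)} For every convex $F\ge0$ satisfying \eqref{E} and every $f\in L^A_{\rm loc}(\Omega)\cap L^2_{\rm loc}(\Omega)$, all local minimizers of \eqref{J} are locally Lipschitz continuous.

\smallskip\noindent
{\rm(iii)} The conclusion of {\rm(ii)} holds for $F(\xi)=\frac12|\xi|^2$.
\end{theorem}

\begin{remark}
If $F$ is smooth and superlinear, with a positive definite Hessian, then Theorem \ref{T1} and the classical theory of Lipschitz solutions imply that local minimizers with $f=0$ are smooth. For degenerate integrands, Theorem \ref{T1} supplies the Lipschitz continuity which is the starting hypothesis in planar works such as \cite{DS, LT}. Nothing is claimed here for systems, for integrands depending on $x$, or for $n\ge3$.
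\end{remark}

\begin{example}
Theorem \ref{T2} applies to $F(\xi)=(|\xi|-1)_+^p+G(\xi)$ and to $F(\xi)=|\xi|^p+G(\xi)$ for every $p>1$ and every convex $G\ge0$. For instance, $G(\xi)=|\xi_2|^q$ with arbitrarily large $q$, and $G(\xi)=e^{\xi_2^2}$, are admissible. By Theorem \ref{T3}, the exponent in \eqref{log2} can be any $\alpha>1$, and it cannot be $\alpha=1$. Theorem \ref{T1} also covers integrands violating \eqref{E}, such as $|\xi|\log(1+|\xi|)+e^{\xi_2^2}$.
\end{example}

\section{A second-order estimate where the gradient is large}

The objective of this section is the following inequality. Denote by $\lambda_F(\xi)$ the smallest eigenvalue of $\nabla^2F(\xi)$.

\begin{theorem}{\rm{\bf[Second-order estimate]}}\label{second}
Given $K$ and $\Lambda$, there exists $T>0$ such that every regular problem with bounds $(K,\Lambda)$ satisfies
\begin{equation}\label{cacc}
\int_{B_1\cap\{|\nabla u|>T\}}\lambda_F(\nabla u)^2\,|\nabla^2u|^2\,dx\le\frac32\int_{B_5}f^2\,dx,
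\end{equation}
and $\osc_{B_{10}}u\le T/4$.
\end{theorem}

The proof rests upon two lemmas. The first one collects lower-order bounds. The use of cones to estimate $\sigma(\nabla u)$ is in the spirit of \cite{DMa}.

\begin{lemma}\label{L1}
There exist $\omega>0$ and $S>0$, depending only on $K$ and $\Lambda$, such that
$$\osc_{B_{10}}u\le\omega\qquad\text{and}\qquad\int_{B_5}\big(5|\sigma(\nabla u)|+|f|\big)\,dx\le S$$
for every regular problem with bounds $(K,\Lambda)$.
\end{lemma}

\begin{proof}
Choose $\rho\in(10,20)$ such that $\int_{\partial B_\rho}|\nabla u|\,d\mathcal H^1\le\Lambda$. Then $\osc_{\partial B_\rho}u\le\Lambda$. For $t\ge\max_{\partial B_\rho}u$, set $U_t=\{x\in B_\rho:u(x)>t\}$. Testing \eqref{EL} with $(u-t)\chi_{U_t}$ and using \eqref{sob} yield
$$\int_{U_t}\sigma(\nabla u)\cdot\nabla u\,dx\le\Lambda\int_{U_t}|\nabla u|\,dx.$$
By \eqref{S} with $L=\Lambda+1$, we get $\int_{U_t}|\nabla u|\,dx\le K(\Lambda+1)|U_t|$. Hence, by \eqref{sob},
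$$\delta\,|U_{t+\delta}|^{\frac12}\le K(\Lambda+1)|U_t|\qquad\text{for $\delta>0$.}$$
Thus, raising the level by $2K(\Lambda+1)|U_t|^{1/2}$ divides $|U_t|$ at least by $4$. Iteration gives
$$\max_{\overline B_\rho}u\le\max_{\partial B_\rho}u+4K(\Lambda+1)|B_{20}|^{\frac12}.$$
The minimum is treated likewise, and the first bound follows.

Next, let $L=1+\omega/5$, and define
$$\varphi(x)=\Big(u(x)-\sup_{B_{10}}u+L(10-|x|)\Big)_+\qquad\text{for $x\in B_{10}$.}$$
This function vanishes on $\partial B_{10}$, is positive in $B_5$, and does not exceed $10L$. Testing \eqref{EL} with $\varphi$ shows that
$$\int_{\{\varphi>0\}}\sigma(\nabla u)\cdot\nabla u\,dx\le L\int_{\{\varphi>0\}}|\sigma(\nabla u)|\,dx+10L\|f\|_{L^1(B_{10})}.$$
By \eqref{S} with $L+1$ in place of $L$,
$$\int_{B_5}|\sigma(\nabla u)|\,dx\le K(L+1)|B_{10}|+10L\|f\|_{L^1(B_{10})}.\qedhere$$
\end{proof}

Now, fix $T=\max\{4\omega,K(2\omega+S+1)\}$. Owing to \eqref{S},
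\begin{equation}\label{large}
\sigma(\xi)\cdot\xi>S|\xi|+2\omega|\sigma(\xi)|\qquad\text{if $|\xi|>T$.}
\end{equation}
For $\xi\in\R^2$, define
\begin{align*}
N_-(\xi)&=\#\{x\in B_1:\nabla u(x)=\xi,\ \det\nabla^2u(x)<0\},\\
N_+(\xi)&=\#\{x\in B_5:\nabla u(x)=\xi,\ \det\nabla^2u(x)>0\}.
\end{align*}

\begin{lemma}\label{L2}
One has that $N_-(\xi)\le N_+(\xi)$ for a.e.\ $\xi$ such that $|\xi|>T$.
\end{lemma}

\begin{proof}
\emph{Step 1. Generic slopes.} For a.e.\ $\xi$, the function
$$z(x)=u(x)-\xi\cdot x$$
has finitely many critical points in $\overline B_5$, which are nondegenerate and have distinct critical values. Indeed, nondegeneracy for a.e.\ $\xi$ follows from Sard's theorem. Near such a $\xi$, the critical points in $\overline B_5$ lie on finitely many distinct smooth branches $x^i(\xi)$. The gradient in $\xi$ of the critical value $u(x^i(\xi))-\xi\cdot x^i(\xi)$ is $-x^i(\xi)$. Hence, two critical values can agree only on a set of measure zero.

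Fix such a $\xi$, with $|\xi|>T$. After a rotation, we may assume that $\xi=|\xi|e_1$. Let $Q=[-3,3]^2\subset B_5$. Components of subsets of $Q$ are understood in the relative topology.

Let $y\in B_1$ be a saddle point of $z$. Set $c=z(y)$ and $\delta=\omega/|\xi|<\frac14$. Split $Q$ into
$$Q^-=Q\cap\{x_1<y_1-\delta\},\qquad\Sigma=Q\cap\{|x_1-y_1|\le\delta\},\qquad Q^+=Q\cap\{x_1>y_1+\delta\}.$$
Since $z(x)-c=u(x)-u(y)-|\xi|(x_1-y_1)$, we have that $z>c$ in $Q^-$ and $z<c$ in $Q^+$. Moreover, $z-c\le2\omega$ in $\Sigma$, whereas $z-c>2\omega$ on the left side of $Q$. Therefore, one component of $\{z>c\}$ contains $Q^-$. All the other ones lie in $\Sigma$, and $z$ has a strictly smaller supremum on them.

\smallskip
\emph{Step 2. A component $P\subset\Sigma$ of $\{z>c\}$ with $y\in\overline P$ does not meet $\partial Q$.} Assume the contrary. Then $P$ meets the top or the bottom side of $Q$, say the top one. By Fubini's theorem, there exist $\alpha\in(1,\frac32)$, $\beta\in(\frac52,3)$ and $\gamma\in(2,3)$ such that the integral of $|\sigma(\nabla u)|$ over the bottom, top and right sides of the rectangle
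$$\mathcal R=[-3,\gamma]\times[\alpha,\beta]$$
is at most $5\int_Q|\sigma(\nabla u)|\,dx$.

The set $P$ is path-connected and contains points with $x_2<1$. Hence, it contains a path $\Gamma\subset\mathcal R\cap\Sigma$ joining the bottom and the top of $\mathcal R$. Let $V$ be the component of $\mathcal R\setminus\Gamma$ containing $\mathcal R\cap Q^-$. Any path in $\mathcal R$ from the left side to the right side meets $\Gamma$, and hence $V\cap Q^+=\emptyset$. Set $\tau=\min_\Gamma(z-c)>0$, and define on $\mathcal R$
$$\psi=\min\Big\{\frac{z-c}\tau,1\Big\}\chi_P,\qquad\varphi=1-(1-\psi)\chi_V.$$
These functions are Lipschitz continuous, since $z=c$ on the relative boundary of $P$, and $\psi=1$ on the relative boundary of $V$, which is contained in $\Gamma$. Moreover,
$$0\le\varphi\le1,\qquad\varphi=0\ \text{ in $\mathcal R\cap Q^-$},\qquad\varphi=1\ \text{ in $\mathcal R\cap Q^+$}.$$
At a.e.\ point, $\nabla\varphi$ equals either $0$ or $(\nabla u-\xi)/\tau$. Monotonicity of $\sigma$ and the divergence theorem thus give
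\begin{align*}
0&\le\int_{\mathcal R}\big(\sigma(\nabla u)-\sigma(\xi)\big)\cdot\nabla\varphi\,dx\\
&=\int_{\mathcal R}f\varphi\,dx+\int_{\partial\mathcal R}\varphi\,\big(\sigma(\nabla u)-\sigma(\xi)\big)\cdot\mathbf n\,d\mathcal H^1
\le S-\sigma(\xi)\cdot\int_{\partial\mathcal R}\varphi\,\mathbf n\,d\mathcal H^1,
\end{align*}
where $\mathbf n$ is the outer normal. The last integral equals $(\beta-\alpha)e_1+\kappa e_2$, with $|\kappa|\le2\delta$, because the values of $\varphi$ on the top and on the bottom can differ only within $\Sigma$. Since $\beta-\alpha>1$ and $\sigma(\xi)\cdot e_1>0$, we obtain
$$\frac{\sigma(\xi)\cdot\xi}{|\xi|}\le S+2\delta|\sigma(\xi)|.$$
This contradicts \eqref{large}.

\smallskip
\emph{Step 3. Pairing saddle points with extrema.} By the Morse lemma, near $y$ there are two sectors where $z>c$, which alternate with two sectors where $z<c$. Call $y$ an \emph{upper} saddle if the two positive sectors lie in different components of $\{z>c\}$.

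Let $y$ be an upper saddle. At least one of these two components lies in $\Sigma$. By Step 2, the supremum of $z$ over any of them lying in $\Sigma$ is attained at an interior local maximum of $z$. By Step 1, the suprema over the two components are different, and the smaller one corresponds to a component in $\Sigma$. Denote this component by $P(y)$, the other one by $\widetilde P(y)$, and the maximum point of $z$ in $P(y)$ by $m(y)$.

The map $m$ is injective on upper saddles. Indeed, suppose that $m(y)=m(y')$, with $z(y)>z(y')$. The connected set $P(y)\cup\{y\}\cup\widetilde P(y)$ is contained in $\{z>z(y')\}$ and meets $P(y')$. Hence, it is contained in $P(y')$, and
$$z(m(y'))=\sup_{P(y')}z\ge\sup_{\widetilde P(y)}z>z(m(y)),$$
a contradiction.

If $y$ is not an upper saddle, then $\{z>c\}\cup\{y\}$ contains a Jordan curve through $y$ which separates the two negative sectors. These sectors therefore lie in different components of $\{z<c\}$. Apply the above argument with $u$, $\xi$, $f$ and $\sigma$ replaced by $-u$, $-\xi$, $-f$ and $-\sigma(-\,\cdot)$. It maps the remaining saddle points injectively into the local minima of $z$ in $Q$. Every nondegenerate extremum in $Q$ is counted by $N_+(\xi)$, and the proof is complete.
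\end{proof}

\begin{proof}[Proof of Theorem \ref{second}]
Let $\mathcal A=\nabla^2F(\nabla u)$ and $X=\mathcal A^{1/2}\,\nabla^2u\,\mathcal A^{1/2}$. The matrix $X$ is symmetric, and its trace is $-f$. Hence,
\begin{equation}\label{alg}
\det X\le\tfrac14f^2,\qquad\lambda_F(\nabla u)^2|\nabla^2u|^2\le|X|^2=f^2-2\det X.
\end{equation}
Since $\det X=\det\nabla^2F(\nabla u)\det\nabla^2u$, the area formula and Lemma \ref{L2} imply that
\begin{align*}
\int_{B_1\cap\{|\nabla u|>T\}}(\det X)_-\,dx&=\int_{\{|\xi|>T\}}N_-(\xi)\det\nabla^2F(\xi)\,d\xi\\
&\le\int_{\{|\xi|>T\}}N_+(\xi)\det\nabla^2F(\xi)\,d\xi
\le\int_{B_5}(\det X)_+\,dx.
\end{align*}
Inequality \eqref{cacc} follows via \eqref{alg}. The bound for the oscillation holds by the choice of $T$.
\end{proof}

\section{Boundedness of the gradient}

Here, the subcritical estimate \eqref{cacc} is upgraded to a pointwise bound.

\begin{theorem}{\rm{\bf[A priori gradient bound]}}\label{apriori}
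Let $(F,f,u)$ be a regular problem with bounds $(K,\Lambda)$, and let $T$ be as in Theorem \ref{second}. Assume that $\lambda_F(\xi)\ge\nu_1|\xi|^{p-2}$ for $|\xi|\ge t_1$, where $p>1$ and $\nu_1,t_1>0$. Then,
\begin{equation}\label{bound}
\sup_{B_{1/2}}|\nabla u|\le c(p)\Big(T+t_1+\Lambda+\big(\nu_1^{-1}\|f\|_{L^{2,1}(B_5)}\big)^{\frac1{p-1}}\Big).
\end{equation}
\end{theorem}

We need three lemmas. The first one is a variant of Stampacchia's iteration, in which the step $h$ takes over the role of the size of the support.

\begin{lemma}\label{L3}
Let $h>0$ and $\Psi\in L^4(\R^2)$. Let $\varphi\ge0$ be a compactly supported Lipschitz function such that $\varphi(x)\varphi(x+he_1)=0$ for all $x$, and
$$\int_{\{\varphi>t\}}|\nabla\varphi|^2\,dx\le\int_{\{\varphi>t\}}\Psi^2\,dx\qquad\text{for $t\ge0$.}$$
Then, $\max\varphi\le12\,h^{1/2}\|\Psi\|_{L^4}$.
\end{lemma}

\begin{proof}
We may assume that $N=\|\Psi\|_{L^4}>0$. Set $\varphi_t=(\varphi-t)_+$ and $\mu(t)=|\{\varphi>t\}|$. By H\"older's inequality, $\|\nabla\varphi_t\|_{L^2}\le N\mu(t)^{1/4}$. Since $\varphi_t\le|\Delta^h\varphi_t|$, we have that $\|\varphi_t\|_{L^2}\le h\|\nabla\varphi_t\|_{L^2}$. By \eqref{sob}, also $\|\varphi_t\|_{L^2}\le\mu(t)^{1/2}\|\nabla\varphi_t\|_{L^2}$. Altogether,
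$$\delta\,\mu(t+\delta)^{\frac12}\le N\min\{h,\mu(t)^{\frac12}\}\,\mu(t)^{\frac14}\qquad\text{for $t\ge0$ and $\delta>0$.}$$
For $j\in\mathbb Z$, let $s_j=\min\{t\ge0:\mu(t)\le4^{-j}h^2\}$. The last inequality shows that
$$s_{j+1}-s_j\le2Nh^{\frac12}\,2^{-|j|/2}.$$
Now, $s_j=0$ for $j$ near $-\infty$, and $s_j\to\max\varphi$ as $j\to\infty$. The conclusion follows by summation in $j$.
\end{proof}

The second lemma is an instance of the known embeddings of Lorentz-Sobolev spaces into Besov spaces. We include the short proof.

\begin{lemma}\label{L4}
Let $f$ be bounded and compactly supported, and let $g=\Phi*f$, where $\Phi(x)=-\frac{x}{2\pi|x|^2}$. Then $\dv g=-f$. If $\ell>0$ and $h_k=2^{-k}\ell$, then
$$\sum_{k\ge0}h_k^{-\frac12}\|\Delta^{h_k}g\|_{L^4(\R^2)}\le c\,\|f\|_{L^{2,1}(\R^2)}$$
for an absolute constant $c$.
\end{lemma}

\begin{proof}
The identity for $\dv g$ is classical. If $1<a<2$, then $\|\Delta^h\Phi\|_{L^a}=c(a)h^{\frac2a-1}$, with $c(a)<\infty$. Young's convolution inequality, with $a=\frac{12}7$ and $a=\frac{12}{11}$, gives
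$$h^{-\frac12}\|\Delta^h(\Phi*v)\|_{L^4}\le c\min\big\{h^{-\frac13}\|v\|_{L^{3/2}},\,h^{\frac13}\|v\|_{L^3}\big\}.$$
Let $E_i=\{2^i<|f|\le2^{i+1}\}$ for $i\in\mathbb Z$. For $v=f\chi_{E_i}$, the right-hand side does not exceed
$$c\,2^i|E_i|^{\frac12}\min\Big\{\frac{|E_i|^{1/2}}h,\frac h{|E_i|^{1/2}}\Big\}^{\frac13}.$$
Sum over $h=h_k$, and then over $i$. It remains to note that $\sum_i2^i|E_i|^{1/2}\le2\|f\|_{L^{2,1}}$.
\end{proof}

The third lemma is where the family of subcritical estimates enters. Set
$$D=\{\xi\in\R^2:|\xi|\le4,\ \xi_1\ge\tfrac14\}.$$

\begin{lemma}\label{L5}
There exists an absolute constant $\varepsilon>0$ with the following property. Let $\sigma:\R^2\to\R^2$ be smooth and monotone, and assume that
$$\big(\sigma(\xi)-\sigma(\eta)\big)\cdot(\xi-\eta)\ge|\xi-\eta|^2\qquad\text{for $\xi,\eta\in D$.}$$
Let $u\in C^\infty(\overline B_1)$ be such that $-\dv\sigma(\nabla u)=f$ and $|\nabla u|\le4$ in $B_1$. If
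$$\|\nabla u\|_{L^1(B_1)}\le\varepsilon,\qquad\|f\|_{L^{2,1}(B_1)}\le\varepsilon,\qquad\|\nabla^2u\|_{L^2(B_1\cap\{\partial_1u>1/8\})}\le\varepsilon,$$
then $\partial_1u(0)<1$.
\end{lemma}

\begin{proof}
All constants in this proof are absolute. Set $w=\partial_1u$ and $\phi=\max\{w,\frac18\}$, so that $\|\nabla\phi\|_{L^2(B_1)}\le\varepsilon$. Assume, by contradiction, that $w(0)\ge1$.

\smallskip
\emph{Step 1. Choice of a rectangle.} The mean value of $\phi$ over $(-\rho,\rho)^2$ is at most $\frac18+\varepsilon$ for $\rho=\frac12$, and tends to $w(0)$ as $\rho\to0$. If $\varepsilon<\frac38$, it therefore equals $\frac12$ for some $\rho<\frac12$. Replace $u$ and $f$ by $\rho^{-1}u(\rho\,\cdot)$ and $\rho f(\rho\,\cdot)$. On the square $Q=(-1,1)^2$, the equation and the bound $|\nabla u|\le4$ still hold. Moreover, $\phi$ has mean value $\frac12$ over $Q$, and
$$\|\nabla\phi\|_{L^2(Q)}\le\varepsilon,\qquad\|f\|_{L^{2,1}(Q)}\le\varepsilon.$$
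Let $\zeta=|\phi-\frac12|$. By the Poincar\'e inequality and the bound $|w|\le4$,
\begin{equation}\label{zeta}
\|\zeta\|_{W^{1,2}(Q)}\le c\varepsilon,\qquad|w-\tfrac12|\le12\,\zeta.
\end{equation}

The function $\Theta(s)=\max_{|x_2|\le1}\zeta(s,x_2)$ satisfies $\|\Theta\|_{L^1(-1,1)}\le c\varepsilon$, by the one-dimensional Sobolev inequality. The weak type inequality for the maximal function provides $a\in(-1,-\frac12)$ and $b\in(\frac12,1)$ such that the mean value of $\Theta$ is at most $c\varepsilon$ over each subinterval of $(-1,1)$ having $a$ or $b$ as an endpoint. Exchanging the variables, we also find $a'\in(-1,-\frac12)$ and $b'\in(\frac12,1)$ such that $\zeta\le c\varepsilon$ on the segments $Q\cap\{x_2=a'\}$ and $Q\cap\{x_2=b'\}$.

Set $\mathcal R=[a,b]\times[a',b']$ and, for $k\ge0$,
$$h_k=2^{-k}(b-a),\qquad\mathcal R_k=[a,b-h_k]\times[a',b'],\qquad w_k=h_k^{-1}\Delta^{h_k}u.$$
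The value $w_k(x)$ is the mean of $w$ over the segment from $x$ to $x+h_ke_1$. Hence, by \eqref{zeta}, there exists $c_1$ such that
\begin{equation}\label{bdry}
|w_k-\tfrac12|\le c_1\varepsilon\qquad\text{on $\partial\mathcal R_k$, for $k\ge0$.}
\end{equation}
Define
$$m_k=\max\Big\{c_1\varepsilon,\ \max_{\mathcal R_k}|w_k-\tfrac12|\Big\},\qquad Z=\{x\in\mathcal R:w(x)<\tfrac14\}.$$
Since $\mathcal R_0$ is a segment, $m_0=c_1\varepsilon$. Observe that $\nabla u\in D$ in $\mathcal R\setminus Z$.

\smallskip
\emph{Step 2. A family of subcritical estimates.} We claim that
\begin{equation}\label{family}
m_k\le c_2\big(\varepsilon+h_k^{-\frac12}|Z|^{\frac14}\big)\qquad\text{for $k\ge0$.}
\end{equation}
Fix $k\ge1$ and a choice of sign, and write $h=h_k$. Let
$$\varphi=\big(\pm(w_k-\tfrac12)-m_{k-1}\big)_+\quad\text{in $\mathcal R_k$,}\qquad\varphi=0\quad\text{elsewhere.}$$
By \eqref{bdry}, $\varphi$ is Lipschitz continuous. If $x$ and $x+he_1$ both belong to $\mathcal R_k$, then $x\in\mathcal R_{k-1}$ and
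$$w_k(x)+w_k(x+he_1)=2w_{k-1}(x).$$
The definition of $m_{k-1}$ thus prevents $\varphi(x)$ and $\varphi(x+he_1)$ from being both positive.

Let $g=\Phi*(f\chi_Q)$. The field $\sigma(\nabla u)-g$ is divergence free in $Q$. Test its increment with $(\varphi-t)_+$, where $t\ge0$. Since $\nabla\varphi=\pm h^{-1}\Delta^h\nabla u$ in $\{\varphi>0\}$, we obtain
$$\int_{\{\varphi>t\}}\Delta^h\big(\sigma(\nabla u)\big)\cdot\Delta^h\nabla u\,dx=\int_{\{\varphi>t\}}\Delta^hg\cdot\Delta^h\nabla u\,dx.$$
The assumptions on $\sigma$ and the bound $|\Delta^h\nabla u|\le8$ imply that
$$\Delta^h\big(\sigma(\nabla u)\big)\cdot\Delta^h\nabla u\ge|\Delta^h\nabla u|^2-64\big(\chi_Z+\chi_Z(\cdot+he_1)\big)\qquad\text{in $\mathcal R_k$.}$$
By Young's inequality, the hypotheses of Lemma \ref{L3} are fulfilled with
$$\Psi=h^{-1}\big(|\Delta^hg|+12\chi_Z+12\chi_Z(\cdot+he_1)\big).$$
On using both signs, we deduce that
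$$m_k\le m_{k-1}+12\,h_k^{-\frac12}\big(\|\Delta^{h_k}g\|_{L^4}+24|Z|^{\frac14}\big).$$
Summation and Lemma \ref{L4} yield \eqref{family}.

Next, we show that
\begin{equation}\label{meas}
|Z|\le25\,\varepsilon^2h_k^2\qquad\text{whenever $m_k\le\tfrac1{20}$.}
\end{equation}
Divide each horizontal section of $\mathcal R$ into $2^k$ segments $I$ of length $h_k$. Since $\phi\ge w$, the mean value of $\phi$ over each $I$ is at least $\frac12-m_k\ge\frac9{20}$. On the other hand, $\phi<\frac14$ in $Z$. If $I$ meets $Z$, then $\int_I|\partial_1\phi|\,dx_1\ge\frac15$, and hence
$$\mathcal H^1(I\cap Z)\le h_k\le25\,h_k^2\int_I|\partial_1\phi|^2\,dx_1.$$
Summing over $I$ and integrating in $x_2$ give \eqref{meas}.

\smallskip
\emph{Step 3. Choice of the step from the measure of the level set.} Let $\theta=1/(40c_2)$. Since $\zeta>\frac14$ in $Z$, \eqref{zeta} implies that $|Z|\le c\varepsilon^2$. If $\varepsilon$ is small, the inequality
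$$h_k^{-\frac12}|Z|^{\frac14}\le\theta$$
therefore holds for $k=0$. Suppose that $|Z|>0$, and let $k$ be the largest index for which it holds. Then $h_k^2<4\theta^{-4}|Z|$. If $\varepsilon\le\theta$, then \eqref{family} gives $m_k\le\frac1{20}$. By \eqref{meas},
$$|Z|\le100\,\theta^{-4}\varepsilon^2|Z|,$$
which is impossible for $\varepsilon<\theta^2/10$.

Consequently, $|Z|=0$, and \eqref{family} reduces to $m_k\le c_2\varepsilon$ for all $k$. For large $k$, the origin belongs to $\mathcal R_k$, and $w_k(0)\to w(0)\ge1$. Hence, $\frac12\le c_2\varepsilon$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{apriori}]
Let $M$ be the maximum of $(1-|x|)^2|\nabla u(x)|$ over $\overline B_1$. It suffices to bound $M$, and we may assume that $M>8(T+t_1)$. Let $x_0\in B_1$ be a maximum point, and set
$$d=\tfrac12(1-|x_0|),\qquad M_0=|\nabla u(x_0)|=\frac M{4d^2}\ge M.$$
Then $|\nabla u|\le4M_0$ in $B_d(x_0)$. After a rotation, we may assume that $\nabla u(x_0)=M_0e_1$. Define
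$$\lambda=\nu_1M_0^{p-2}\min_{1/8\le t\le4}t^{p-2},$$
so that $\lambda_F(\xi)\ge\lambda$ if $M_0/8\le|\xi|\le4M_0$. Let
$$\widetilde u(x)=\frac{u(x_0+dx)}{dM_0},\qquad\widetilde\sigma(\xi)=\frac{\sigma(M_0\xi)}{\lambda M_0},\qquad\widetilde f(x)=\frac{d\,f(x_0+dx)}{\lambda M_0}.$$
Then $-\dv\widetilde\sigma(\nabla\widetilde u)=\widetilde f$ and $|\nabla\widetilde u|\le4$ in $B_1$, and $\partial_1\widetilde u(0)=1$. As $D$ is convex, $\widetilde\sigma$ satisfies the assumptions of Lemma \ref{L5}. Furthermore,
$$\|\nabla\widetilde u\|_{L^1(B_1)}\le\frac{4\Lambda}M,\qquad\|\widetilde f\|_{L^{2,1}(B_1)}\le\frac{\|f\|_{L^{2,1}(B_5)}}{\lambda M_0},$$
and, by \eqref{cacc},
$$\|\nabla^2\widetilde u\|_{L^2(B_1\cap\{\partial_1\widetilde u>1/8\})}\le\frac{2\|f\|_{L^{2,1}(B_5)}}{\lambda M_0}.$$
By Lemma \ref{L5}, at least one of these three bounds exceeds $\varepsilon$. Since $\lambda M_0\ge c(p)\nu_1M^{p-1}$ for some $c(p)>0$, inequality \eqref{bound} follows.
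\end{proof}

\section{Smooth approximation}

The a priori estimates are transferred to arbitrary local minimizers by the next result. As in the modular approximation of \cite[Section 5]{ACPS}, Jensen's inequality makes up for the absence of a doubling condition.

\begin{theorem}{\rm{\bf[Approximation by regular problems]}}\label{approx}
Let $F$ be as in Theorem \ref{T1} or as in Theorem \ref{T2}. Let $B=B_{20}\Subset\Omega$, let $f\in L^{2,1}_{\rm loc}(\Omega)$, and let $u$ be a local minimizer of \eqref{J}. Then, there exist regular problems $(F_j,f_j,u_j)$ with common bounds $(K,\Lambda)$, a function $v\in W^{1,1}(B)$, and $t_1>0$, such that:

\smallskip\noindent
{\rm(i)} $K$ and $t_1$ depend only on $F$, and $\Lambda$ depends only on $F$ and on upper bounds for $\int_BF(\nabla u)\,dx$ and $\|f\|_{L^2(B)}$;

\smallskip\noindent
{\rm(ii)} $\|f_j\|_{L^{2,1}(B)}\le\|f\|_{L^{2,1}(B)}$;

\smallskip\noindent
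{\rm(iii)} $\nabla u_j\rightharpoonup\nabla v$ in $L^1(B)$, and $|\nabla u|\le\max\{|\nabla v|,t_1\}$ a.e.\ in $B$;

\smallskip\noindent
{\rm(iv)} if \eqref{E} holds, then $\lambda_{F_j}(\xi)\ge c(p)\nu|\xi|^{p-2}$ for $|\xi|\ge t_1$, with $c(p)>0$.
\end{theorem}

\begin{proof}
\emph{Step 1. The integrands.} If \eqref{E} is not assumed, set $H=0$, $m=2$ and $t_1=t_0$. If \eqref{E} holds, set $m=\max\{p,2\}$, $t_1=6t_0$ and $H(\xi)=\vartheta(|\xi|)$, where
$$\vartheta(0)=\vartheta'(0)=0,\qquad\vartheta''(t)=\nu\min\{1,p-1\}\,\varrho(t)\,t^{p-2},$$
and $\varrho:[0,\infty)\to[0,1]$ is smooth, vanishes in $[0,2t_0]$, and equals $1$ in $[3t_0,\infty)$. The eigenvalues of $\nabla^2H(\xi)$ are $\vartheta''(|\xi|)$ and $\vartheta'(|\xi|)/|\xi|$. They vanish for $|\xi|\le2t_0$, never exceed $\nu|\xi|^{p-2}$, and are at least $c(p)\nu|\xi|^{p-2}$ for $|\xi|\ge t_1$. In both cases, $G=F-H$ is convex in $\R^2$, and $F$ is not affine on any nondegenerate segment in $\{|\xi|>t_1\}$.

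Let
$$G_j(\xi)=\inf_{\eta\in\R^2}\big(G(\eta)+j|\xi-\eta|^2\big).$$
These Moreau envelopes are convex, increase to $G$, and satisfy $0\le\nabla^2G_j\le2jI$. The function $G_1+H$ is superlinear. Indeed, $G_1$ is superlinear if $H=0$. Otherwise, $H$ is superlinear and $G_1$ has an affine minorant. Let $\widehat G_j$ be the convolution of $G_j$ with a radial mollifier supported in $B_{1/j}$. Then $G_j\le\widehat G_j\le G_j+\frac1j$.

Let $\overline u_j\in C^\infty(\overline B)$ be mollifications of $u$ converging to $u$ in $W^{1,1}(B)$. By Jensen's inequality,
$$\limsup_{j\to\infty}\int_BF(\nabla\overline u_j)\,dx\le\int_BF(\nabla u)\,dx.$$
Choose $\epsilon_j\in(0,1)$ such that $\epsilon_j\int_B(1+|\nabla\overline u_j|^2)^{m/2}\,dx\le\frac1j$, and set
$$F_j(\xi)=\widehat G_j(\xi)+H(\xi)+\epsilon_j(1+|\xi|^2)^{\frac m2}.$$
Property (iv) is clear, and
\begin{equation}\label{energy}
\limsup_{j\to\infty}\int_BF_j(\nabla\overline u_j)\,dx\le\int_BF(\nabla u)\,dx.
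\end{equation}

The functions $F_j$ are locally uniformly bounded, and have the common superlinear minorant $G_1+H$. If $\sigma_j=\nabla F_j$, then, by convexity,
$$\sigma_j(\xi)\cdot\xi\ge F_j(\xi)-F_j(0),\qquad\sigma_j(\xi)\cdot\xi\ge2L|\sigma_j(\xi)|+F_j(\xi)-\max_{|\eta|=2L}F_j(\eta).$$
Averaging these inequalities yields \eqref{S}, with $K$ depending only on $F$.

\smallskip
\emph{Step 2. The minimizers.} Let $f_j$ be mollifications of $f\chi_B$ converging to $f$ in $L^2(B)$. They satisfy (ii). Let $u_j$ minimize $\int_B(F_j(\nabla u_j)-f_ju_j)\,dx$ in $\overline u_j+W^{1,m}_0(B)$. As recalled in Section 2, $u_j$ is smooth in $B$ and solves the Euler equation. By minimality,
\begin{equation}\label{min}
\int_BF_j(\nabla u_j)\,dx\le\int_BF_j(\nabla\overline u_j)\,dx+\int_Bf_j(u_j-\overline u_j)\,dx.
\end{equation}
By \eqref{sob}, the last integral is at most $\|f\|_{L^2(B)}\|\nabla u_j-\nabla\overline u_j\|_{L^1(B)}$. Since $G_1+H$ is superlinear, \eqref{energy} and \eqref{min} provide a bound for $\int_B(G_1+H)(\nabla u_j)\,dx$, for large $j$. Discarding finitely many indices, we obtain (i) and the equi-integrability of $\{\nabla u_j\}$.

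Along a subsequence, $u_j-\overline u_j$ converges weakly in $W^{1,1}_0(B)$ and in $L^2(B)$. Write its limit as $v-u$. Fix $i$. Since $F_j\ge G_i+H$ for $j\ge i$, lower semicontinuity, \eqref{energy} and \eqref{min} give
$$\int_B(G_i+H)(\nabla v)\,dx\le\int_BF(\nabla u)\,dx+\int_Bf(v-u)\,dx.$$
On letting $i\to\infty$, we see that $v$ is a minimizer in $u+W^{1,1}_0(B)$ as well. Comparison with $\frac12(u+v)$ shows that $F$ is affine on the segment joining $\nabla u(x)$ and $\nabla v(x)$, for a.e.\ $x\in B$. Hence, either $\nabla u(x)=\nabla v(x)$, or this segment lies in $\{|\xi|\le t_1\}$. This proves (iii).
\end{proof}

\section{Proofs of the main results}

In the first two proofs, we may assume that $B_R(x_0)=B_{20}$. Indeed, replacing $u$ and $f$ by $r^{-1}u(x_0+r\,\cdot)$ and $rf(x_0+r\,\cdot)$, with $r=R/20$, does not affect $F$, the mean value of $F(\nabla u)$, or the norm of $f$. We denote by $(F_j,f_j,u_j)$ the regular problems given by Theorem \ref{approx}, and by $T$ the corresponding number from Theorem \ref{second}.

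\begin{proof}[Proof of Theorem \ref{T1}]
Here $f_j=0$. By \eqref{cacc}, $\nabla u_j$ is locally constant in the open set $U=B_1\cap\{|\nabla u_j|>T\}$. By continuity, each component of $U$ is relatively closed in $B_1$. If $U$ were not empty, then $u_j$ would be affine in $B_1$, with slope larger than $T$. This contradicts the bound $\osc_{B_{10}}u_j\le T/4$. Thus, $|\nabla u_j|\le T$ in $B_1$. By Theorem \ref{approx} (iii), $|\nabla u|\le\max\{T,t_1\}$ a.e.\ in $B_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
By Theorem \ref{approx} (i), (ii) and (iv), Theorem \ref{apriori} bounds $|\nabla u_j|$ in $B_{1/2}$ uniformly in $j$, by a constant with the stated dependence. The bound is inherited by $\nabla v$ under weak convergence. The conclusion follows from Theorem \ref{approx} (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Assume (i), and let $f\in L^A_{\rm loc}(\Omega)$. If $A$ takes the value $\infty$, then $f$ is locally bounded. Otherwise, let $E\subset\Omega$ be compact, choose $\lambda$ such that $A(|f|/\lambda)\in L^1(E)$, and set $\mu(t)=|\{x\in E:|f(x)|>\lambda t\}|$. Since $A(t)/t\le A'(t)$, for large $s$ we have that
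$$\int_s^\infty\mu(t)^{\frac12}\,dt\le\Big(\int_s^\infty A'(t)\mu(t)\,dt\Big)^{\frac12}\Big(\int_s^\infty\frac t{A(t)}\,dt\Big)^{\frac12}<\infty.$$
Hence, $f\in L^{2,1}_{\rm loc}(\Omega)$, and (ii) follows from Theorem \ref{T2}. Plainly, (ii) implies (iii).

Finally, suppose that (i) fails. We may assume that $0\in\Omega$. For $i\ge0$, set
$$a_i=\frac{4^i}{A(2^i)+4^i},\qquad s_i=a_0+\dots+a_i,\qquad r_i=2^{-i}\frac{a_i}{s_i}.$$
The failure of \eqref{super} implies that $\sum a_i=\infty$. By the Abel-Dini theorem, $\sum a_i/s_i=\infty$ and $\sum a_i/s_i^2<\infty$. Define
$$\phi=\sup_{i\ge0}2^i\chi_{(0,r_i)},\qquad f(x)=\phi(|x|)\,\chi_{\{x_1>|x_2|\}}(x).$$
Then
$$\int_{\R^2}\big(A(f)+f^2\big)\,dx\le\pi\sum_i\frac{a_i}{s_i^2}<\infty,\qquad\int_0^1\phi\,dr\ge\frac12\sum_i\frac{a_i}{s_i}=\infty.$$
The logarithmic potential $u=-\frac1{2\pi}\log|\cdot|*f$ is a local minimizer of \eqref{J} for $F(\xi)=\frac12|\xi|^2$. For $0<t<1$, it is harmonic near $-te_1$, and
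$$\partial_1u(-te_1)=\frac1{2\pi}\int_{\R^2}\frac{y_1+t}{|y+te_1|^2}f(y)\,dy\ge c\int_t^1\phi\,dr$$
with $c>0$. The right-hand side tends to $\infty$ as $t\to0^+$. Hence, $u$ is not Lipschitz continuous near $0$, and (iii) fails.
\end{proof}

\end{document}
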